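\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\title{Interior hot spots in nearly spherical domains\\
and in convex domains of dimension thirteen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\geq3$, the hot spots conjecture fails for smooth domains
arbitrarily close to the ball in $C^1$, and holds for all domains close enough to
the ball in $C^{1,\alpha}$. In the same dimensions, starlike domains come
arbitrarily close to the largest hot spots ratio possible for Lipschitz domains.
We also construct convex counterexamples in every dimension $d\geq13$. The main
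tool is a linear differential equation describing how a boundary perturbation of
small slope, spread over many scales, changes the Hessian of the eigenfunction at
its maximum.
\end{abstract}

\section{Introduction}

We prove three theorems about \emph{first eigenfunctions}, meaning real
eigenfunctions for the first positive Neumann eigenvalue $\lambda_1$. For a
function $\varphi$ on the unit sphere $\Sph\subset\R^d$, put
$\Omega(\varphi)=\{r\omega:\omega\in\Sph,\ 0\leq r<1+\varphi(\omega)\}$.

\begin{theorem}\label{near}
Let $d\geq3$.
\begin{enumerate}[label=(\roman*)]
\item For every $\eta>0$ there is $\varphi\in C^\infty(\Sph)$ with
$\|\varphi\|_{C^1}<\eta$ such that $\lambda_1$ is simple on
$\Omega=\Omega(\varphi)$, and the first eigenfunction satisfies
\[
\max_{\overline\Omega}u>\max_{\partial\Omega}u,\qquad
\min_{\overline\Omega}u<\min_{\partial\Omega}u.
\]
\item For every $\alpha\in(0,1)$ there is $\eta>0$ such that, if
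$\|\varphi\|_{C^{1,\alpha}}<\eta$, every first eigenfunction of
$\Omega(\varphi)$ attains its maximum and minimum only on the boundary.
\end{enumerate}
\end{theorem}

Let $\mu_B$ be the first positive Neumann eigenvalue of the unit ball, let
$j_\beta(|x|)$ be the radial solution of $-\Delta j=\beta j$ with $j(0)=1$, and
put $S_d=1/j_{\mu_B}(1)$. For example, $S_3=2.386\ldots$ De Dios Pont, Hsu and
Taylor \cite{DHT} proved that $S_d$ is the supremum of
$\max_{\overline\Omega}u/\max_{\partial\Omega}u$ over first eigenfunctions of all
bounded Lipschitz domains in $\R^d$, and that it is not attained. The constant in
the next theorem is therefore optimal.

\begin{theorem}\label{ratio}
For $d\geq3$ and $\eta>0$, some bounded Lipschitz domain $\Omega\subset\R^d$,
starlike about $0$, has simple $\lambda_1$ and a first eigenfunction with
\[
u(0)>u(x)\quad(x\in\overline\Omega\setminus\{0\}),\qquad
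u(0)>(S_d-\eta)\max_{\partial\Omega}u.
\]
\end{theorem}

\begin{theorem}\label{convex}
For every $d\geq13$, some smooth bounded convex domain $\Omega\subset\R^d$ has
simple $\lambda_1$ and a first eigenfunction with
$\max_{\overline\Omega}u>\max_{\partial\Omega}u$.
\end{theorem}

The hot spots conjecture of Rauch places the extrema of first eigenfunctions on
the boundary; see \cite{BB} for its formulations. The planar counterexamples of
Burdzy and Werner \cite{BW}, Bass and Burdzy \cite{BaB}, and Burdzy \cite{Bu} have
holes. After positive results for several planar classes \cite{BB,JN,ABlip,JM},
OpenAI \cite{OpenAI} gave a proof for all smooth simply connected planar domains,
which Ba\~nuelos \cite{Ban} extended to Lipschitz boundaries. By those preprints,
Theorems \ref{near}(i) and \ref{ratio} have no analogue for $d=2$. For positive
results in higher dimensions, see Kennedy and Rohleder \cite{KR}.

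The work closest to Theorems \ref{near} and \ref{ratio} is that of Atar and Burdzy
\cite{AB}. They found a starlike Lipschitz counterexample in $\R^3$, made of a
ball and a long radial honeycomb, and showed that its ratio exceeds $1$.
Theorem~\ref{ratio} keeps all their conclusions, with the optimal ratio and in
every dimension $d\geq3$. The domains of Theorem~\ref{near}(i) are starlike about
every point of the ball of radius $1-2\eta$ when $\eta$ is small.

The work closest to Theorem~\ref{convex} is that of de Dios Pont \cite{dDP}, who
obtained convex counterexamples in all sufficiently high dimensions. No threshold
is computed there, and the author expects the one given by his argument to be too
large for practical interest. We know of no earlier explicit dimension. The convex
problem for $3\leq d\leq12$ is not settled here, and we do not claim that $13$ is
minimal.

\subsection{Notation}

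We write $B_r$ for the open ball of radius $r$ about $0$, $B=B_1$, and $n$ for the
outward normal. Neumann conditions are understood weakly. The letters $C,c_0$
denote positive constants whose values can vary. A vector is \emph{positive} if
all its entries are. We write $\Omega_m\to\Omega$ if these domains are radial
graphs about a common center, their radial functions are positive, uniformly
Lipschitz and uniformly convergent, and the gradients of those functions converge
in measure. This includes Hausdorff convergence of convex domains.

\subsection{Outline and organization}

Suppose that $u$ has its maximum at a boundary point. A perturbation of slope
$\eps$, acting on the distances between $e^{-T/\eps}$ and $1$ from that point,
barely changes $u$, but it changes the Hessian at the point by an amount of order
one. A ridge averages a tangential second derivative with the normal one, and a
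groove drives them apart. Two ridges and a groove reverse the sign of the normal
second derivative, which proves Theorem~\ref{near}(i).

Grooves destroy convexity. For Theorem~\ref{convex}, ten ridges first make the
normal second derivative very small. After two thin directions are added, one
further convex cut makes it change sign.

Maz'ya and McOwen \cite{MM1,MM2} used a dynamical system in $\log(1/r)$ to study
the linear part of a solution at a point. Our equation is an analogue for the
quadratic part, derived here by a Campanato iteration. Perturbing a box, and using
extra dimensions to produce a weight, are ideas also found in \cite{dDP}.
Theorem~\ref{ratio} has a separate proof. It combines the radial extension of a
ball from \cite{AB} with the idea, from \cite{DHT}, of tuning an attachment of
small volume to a frequency just below $\mu_B$.

The domains are described in Section~\ref{construction} and the differential
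equation in Section~\ref{limit}. Seven lemmas are stated in Section~\ref{aux},
applied in Section~\ref{main}, and proved in Section~\ref{proofs}.

\section{Construction of the domains}\label{construction}

\subsection{A polygon}

Take an equilateral triangle centered at $0\in\R^2$, with barycentric coordinates
$\xi_1,\xi_2,\xi_3$, and consider functions invariant under its six symmetries. By
reflection, invariant Neumann eigenfunctions are periodic for the lattice of
vertices and have hexagonal symmetry. The six shortest dual vectors form one
orbit. Hence the first positive invariant eigenvalue is simple, with eigenfunction
$-\sum_j\cos2\pi\xi_j$. This function equals $3/2$ at the center, is at most $1$
on the boundary, and equals $1$ at the midpoints of the sides.

Let $D$ be the interior of the convex hull of the triangle and three short
segments, parallel to its sides and placed symmetrically just outside their
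midpoints. It has three short sides (class $1$) and six others (class $2$). Write
\[
D=\{N_1<1,\ N_2<1\},
\]
where $N_i$ is the maximum of the linear forms that equal $1$ on the sides of
class $i$. Let $0<\Lambda_1\leq\Lambda_2\leq\cdots$ be the positive invariant
eigenvalues of $D$. By Lemma~\ref{stable} below, we can fix $D$ so close to the
triangle that $\Lambda_1<\Lambda_2$ and an eigenfunction for $\Lambda_1$, of mean
square one, satisfies
\begin{equation}\label{polygon}
\psi_D(0)>\max_{\partial D}\psi_D,\qquad
\psi_D>0\ \text{ on the sides of class }1.
\end{equation}

\subsection{Model cones and admissible domains}

The model cones are $\Gamma=\R^k\times V\subset\R^d$, where $V\subset\R^l$,
$d=k+l\geq3$, and either
\[
l=1,\ \ V=\{z>0\},\qquad\text{or}\qquad
l=3,\ \ V=V_\theta=\{(y',z):z>0,\ y'\in\theta zD\}.
\]
Points are written $x=(w,y)$, and $\rho=|y|$. \emph{Invariant} now refers to the
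sign changes of the $w_i$ and, if $l=3$, the symmetries of $D$. For
$H=(a_1,\ldots,a_k;c)$ put
\[
Q_H(x)=\tfrac12\Big(\sum_ia_iw_i^2+c\rho^2\Big).
\]
The field $\nabla Q_H$ is tangent to all faces and edges of $\Gamma$.

Let $\Sigma_\theta=V_\theta\cap\{\rho=1\}$, with positive invariant Neumann
eigenvalues $\mu_1\leq\mu_2\leq\cdots$ and eigenfunctions $\phi_j$ of mean square
one. We always take $\theta$ so small that $\mu_1\geq20$ and $\rho\leq2z$ on
$V_\theta$. Then both models have the following property.
\begin{itemize}
\item[(G)] An invariant homogeneous Neumann harmonic function in
$H^1_{\rm loc}(\overline\Gamma)$ is a constant, or a form $Q_H$, or has degree at
least $4$.
\end{itemize}
Indeed, the part depending only on $(w,\rho)$ is an even harmonic polynomial on
$\R^d$. The coefficient of $\phi_j$ solves $(-\Delta+\mu_j\rho^{-2})U=0$. Its
degree is at least $4$ because $\rho^4$ is the ground state of
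$-\Delta_{\Sph}+20\rho^{-2}$.

An invariant domain $\Omega$, given by a Lipschitz radial function about some
center, is \emph{admissible} if:
\begin{itemize}
\item near $0$ it coincides with $\Gamma$ or, when $l=1$, with $\{z>h(w)\}$ for a
smooth $h$ with $h(0)=0$;
\item $\lambda_1$ is simple, and a first eigenfunction $u$ has its unique maximum
at $0$.
\end{itemize}
We normalize $u(0)=1$. Simplicity makes $u$ invariant. Boundary regularity, or
separation of variables and (G), gives $u(0)-u=Q_H+o(|x|^2)$ with
$\Delta Q_H=\lambda_1$. We call $H$ the \emph{Hessian} of $\Omega$.

In the perturbations below, $T>0$ is fixed, $\eps\downarrow0$, and
$\delta=e^{-T/\eps}$.

\subsection{Ridges and grooves}\label{folds}

Let $\Omega$ be admissible with $l=1$. A \emph{ridge} (sign $+$) or \emph{groove}
(sign $-$) in direction $i$ replaces $\Omega$, in a fixed neighborhood of $0$, by
the image of $\Gamma$ under
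\[
\Phi_\eps(w,z)=\big(w,\ z+h(w)\pm\eps(|w_i|-\delta)_+\big).
\]
For nearly spherical domains, we cut off the added term by a fixed smooth
invariant function equal to $1$ near $0$, and make the mirror image change at the
opposite pole. For a ridge on a convex domain with $h=0$, we take instead the
convex set $\Omega\cap\{z>\eps(|w_i|-\delta)_+\}$. In both cases the new domains
satisfy $\Omega_\eps\to\Omega$. Put $X=(0,\pm|w_i|)$.

\subsection{Two thin directions and the last cut}\label{cut}

For a convex admissible $\Omega'\subset\R^{k+1}$ with $h=0$, define
\begin{equation}\label{pencil}
K_\theta=\{(w,y',z):(w,z)\in\Omega',\ y'\in\theta\min(z,\theta)D\}.
\end{equation}
This set is convex, and near $0$ it equals $\Gamma=\R^k\times V_\theta$.

Let $k\geq10$, $t=w_1$, and $\tilde w=(w_6,\ldots,w_{10})$. We call these six
coordinates, and their indices, \emph{active}. For small $0<t_1<t_2$, put
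\begin{equation}\label{fdef}
f=\max\big\{\tfrac34\rho+\tfrac13|t|,\ |\tilde w|\big\},\qquad
f_i=\max\big\{\tfrac34\rho+\tfrac13\max(|t|,t_i\rho),\ |\tilde w|\big\},
\end{equation}
and $f_i^\delta=(f_i-\delta)_+$. All these functions are convex. The \emph{last
cut} produces the convex domains
\begin{equation}\label{last}
\Omega_\eps=K_\theta\cap\Gamma_\eps,\qquad
\Gamma_\eps=\{N_i(y')<\theta(z-\eps f_i^\delta),\ i=1,2\},
\end{equation}
and $\Omega_\eps\to K_\theta$.

To straighten $\Gamma_\eps$, note that the vertices of $\{N_1<1+s,\ N_2<1\}$ are
affine in $s$ for small $|s|$. This polygon is therefore $(I+sY)D$, where $Y$ is
continuous and is linear on the sector over each side of $D$. Consider
\[
(w,y',z)\longmapsto\big(w,\ (I+sY)^{-1}y',\ z-\eps f_2^\delta\big),\qquad
s=\frac{\eps(f_2^\delta-f_1^\delta)}{z-\eps f_2^\delta},
\]
with $s=0$ where $f_1=f_2$. Elsewhere in $\Gamma$ we have $f_2\leq Cz$, so
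$|s|+z|\nabla s|\leq C\eps$. The map thus differs from the identity by a
$C\eps$-Lipschitz map, and it takes $\Gamma_\eps$ onto $\Gamma$. Let $\Phi_\eps$
be its inverse, and put $X=\big(0,\ (f_2-f_1)Y(y')/z,\ f_2\big)$.

Both here and in Section~\ref{folds}, $\Phi_\eps$ fixes $0$ and commutes with the
symmetries, and $X$ is Lipschitz and homogeneous of degree one. The formulas give
\begin{gather}
|D\Phi_\eps(x)-I|\leq C\big(\eps\mathbf1_{\{|x|>\delta/C\}}+|x|\big),\label{A}\\
\eps^{-1}\big(D\Phi_\eps(rx)-I\big)\to DX(x)\ \text{ a.e.,}\quad
\text{whenever }\ \eps\log(1/r)\to\tau\in(0,T).\label{B}
\end{gather}

\subsection{A ball with fins}\label{fins}

Fix $\beta\in(0,\mu_B)$. Choose $R>1$ so that $\beta$ is the lowest eigenvalue of
the annulus $1<|x|<R$, with Dirichlet condition at $1$ and Neumann condition at
$R$. This is possible because that eigenvalue moves continuously from $\infty$ to
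$0$ as $R$ increases. Choose unit vectors $p_1,\ldots,p_N$, $N\geq d$, any $d$ of
which are independent, and set
\begin{equation}\label{findomain}
U_\eps=\{\omega\in\Sph:\min_j|p_j\cdot\omega|<\eps\},\qquad
\Omega^{\rm fin}_\eps=B\cup\{r\omega:0<r<R,\ \omega\in U_\eps\}.
\end{equation}
This domain is starlike and centrally symmetric. For small $\eps$ it is Lipschitz.
Indeed, in suitable smooth local coordinates it is built from half-spaces
$\{x_j<0\}$ by unions and intersections, so it is a Lipschitz subgraph in the
diagonal direction. Let $E=\Sph\cap\bigcup_jp_j^\perp$, and let $\nu$ be the
normalized $(d-2)$-dimensional measure on $E$.

\section{The limiting differential equation}\label{limit}

Let $g=-X\cdot n$ be the inward displacement of $\partial\Gamma$. Put
\[
J_H=\sum_j(a_j-c)\,w_j\partial_{w_j}g,\qquad
Z_i=\partial_{w_i}^2|x|^{2-d},\qquad \kappa=(d-2)|\Gamma\cap\Sph|.
\]
In the time variable $\tau=\eps\log(1/r)$, the Hessian will follow the linear
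system
\begin{equation}\label{ode}
\kappa\,a_i'=-\int_{\partial\Gamma\cap\Sph}J_HZ_i,\qquad l\,c'=-\sum_ia_i'.
\end{equation}

\subsection{The equation for a ridge or a groove}

Here $g=\pm|w_i|$. On the unit sphere of $\R^{d-1}$, the integral of
$|w_i|(dw_j^2-1)$ is $0$ for $j\ne i$ and is $\int|w_i|$ for $j=i$. Hence, for a
constant $\kappa_d>0$,
\begin{equation}\label{foldode}
(a_i-c)'=\mp\kappa_d(a_i-c),\qquad(a_i+c)'=0,\qquad a_j'=0\quad(j\ne i).
\end{equation}

\subsection{The equation for the last cut}\label{cutode}

On the faces of class $i$ we have $g=\sigma_if_i$, where the constant $\sigma_i>0$
is comparable to $\theta$. By homogeneity, the integral in \eqref{ode} can be
taken over $\R^k\times\partial\Sigma_\theta$ instead. Now integrate out the $k-6$
inactive variables. For inactive $i$ the result is $a_i'=0$. For active $i,j$,
define
\[
M_{ij}(f)=\frac1{2|S^4|}\int_{\R^6}w_j\partial_jf\,\partial_i^2G\,dw,\qquad
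G=(1+|w|^2)^{-7/2},
\]
with $f$ evaluated at $\rho=1$. After time is multiplied by a positive constant,
\eqref{ode} becomes
\begin{equation}\label{pump}
a_i'=-\sum_jM_{ij}(a_j-c),\qquad 3c'=-\sum_ia_i',
\end{equation}
where the indices are active and $M$ is a convex combination of $M(f_1)$ and
$M(f_2)$. In particular $M\to M(f)$ as $t_2\to0$, uniformly in $\theta$.

\section{Auxiliary results}\label{aux}

\begin{lemma}[Stability]\label{stable}
If $\Omega_m\to\Omega$, each Neumann eigenvalue converges. If $\lambda_1(\Omega)$
is simple, with eigenfunction $u$, then $\lambda_1(\Omega_m)$ is simple for large
$m$, and suitable eigenfunctions satisfy $u_m(x_m)\to u(x)$ whenever
$\overline\Omega_m\ni x_m\to x$. The same holds within a symmetry class.
\end{lemma}

\begin{lemma}[Evolution of the Hessian]\label{evolve}
Let $\Omega_\eps$ come from an admissible domain with Hessian $H_0$ by a ridge, a
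groove, or the last cut. Let $u_\eps$ be its eigenfunction from
Lemma~\ref{stable}, and let $H(\tau)$ solve \eqref{ode} with $H(0)=H_0$. Put
\[
v_\eps=u_\eps(0)-u_\eps\circ\Phi_\eps,\qquad v_{\eps,r}(x)=r^{-2}v_\eps(rx).
\]
Suppose that $\eps\to0$, $r\to0$, and $\min\{T,\eps\log(1/r)\}\to\tau$.
\begin{enumerate}[label=(\roman*)]
\item We have $v_{\eps,r}\to Q_{H(\tau)}$ locally uniformly on $\overline\Gamma$.
\item If $0<\tau<T$ and $X\cdot\nabla Q_{H(\tau)}=0$, there are vectors $H_\eps$
such that a subsequence of $(v_{\eps,r}-Q_{H_\eps})/\eps$ converges locally
uniformly on $\overline\Gamma$. Its limit $e\in H^1_{\rm loc}(\overline\Gamma)$ is
invariant and, with $H=H(\tau)$,
\begin{equation}\label{corrector}
\Delta e=0\ \text{ in }\Gamma,\qquad \partial_ne=-J_H\ \text{ on }\partial\Gamma,
\qquad|e|\leq C(1+|x|)^3.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}[Starting domains]\label{start}
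\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A slightly prolate spheroid in $\R^d$, $d\geq3$, with one pole at $0$, is
admissible. Its Hessian is $(a,\ldots,a;c)$ with $0<a<c$.
\item For small $s>0$, the convex domain $\{0<z<\pi,\ \max_i|w_i|<1+sz\}$ is
admissible. Its Hessian is positive and tends to $(0,\ldots,0;1)$ as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Thin directions]\label{thin}
If $\Omega'$ in \eqref{pencil} has positive Hessian $(a;c)$, then $K_\theta$ is
admissible for small $\theta$, and its Hessian tends to $(a;c/3)$ as $\theta\to0$.
\end{lemma}

\begin{lemma}[Change of sign]\label{sign}
There is $\eta_0>0$ with the following property. Let $t_2<\eta_0$, and let $H(0)$
be positive, with $|c-2^{-10}/3|<\eta_0$ and $|a_i-2^{-i}|<\eta_0$ for active $i$.
For the last cut there are then $0<\tau_*<T$ such that the solution of \eqref{ode}
has $c>0$ on $[0,\tau_*)$ and $c<0$ on $(\tau_*,T]$. On $[0,T]$ all $a_i$ are
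positive, and the active ones lie in $[2^{-11},1]$.
\end{lemma}

\begin{lemma}[The transverse profile]\label{profile}
Fix a small $t_2$, and then a sufficiently small $t_1$. There are arbitrarily
small $\theta$ for which the last cut has the following property. If $H=(a;0)$ has
its active entries in $[2^{-11},1]$, then every invariant solution of
\eqref{corrector} satisfies
\[
e(0,y)>e(0,y_*)\qquad(y\in\partial\Sigma_\theta),
\]
where $y_*=(0,0,1)$.
\end{lemma}

\begin{lemma}[Thin fins]\label{finlemma}
Let $G_\beta$ be the kernel of $(-\Delta-\beta)^{-1}$ on $B$ with Neumann
conditions. For small $\eps$, the eigenvalue $\lambda_1(\Omega_\eps^{\rm fin})$ is
simple, and it tends to $\beta$ as $\eps\to0$. Suitable first eigenfunctions
converge, locally uniformly on $\overline B\setminus E$, to
\[
W_\nu(x)=-\int G_\beta(x,\omega)\,d\nu(\omega).
\]
\end{lemma}

\section{Proofs of the main theorems}\label{main}

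\subsection{The effect of one ridge}\label{oneridge}

Let $\Omega$ be admissible with $l=1$ and positive Hessian, and add a ridge in
direction $i$. By \eqref{foldode}, $H(\tau)$ stays positive. Maximum points of
$u_\eps$ tend to $0$ by Lemma~\ref{stable}. If $\Phi_\eps(x_\eps)$ were such a
point with $x_\eps\ne0$, then Lemma~\ref{evolve}(i) with $r=|x_\eps|$ would give,
along a subsequence, a unit vector $\xi$ with $Q_{H(\tau)}(\xi)\leq0$. This is
impossible, so $\Omega_\eps$ is admissible for small $\eps$. The same lemma, with
$r\to0$ fast enough, shows that its Hessian tends to $H(T)$.

Taking $T$ large and then $\eps$ small, we conclude that \emph{a ridge preserves
admissibility and positivity and, up to an arbitrarily small error, replaces $a_i$
and $c$ by their average and leaves the other entries unchanged.}

\subsection{Proof of Theorem~\ref{near}(i)}

Start with a spheroid from Lemma~\ref{start}(i). Add a ridge in direction $2$, and
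then one in direction $1$. The entry $a_2$ is now close to $(a+c)/2$, while the
normal entry is close to the smaller number $(3a+c)/4$.

Next add a groove in direction $2$. By \eqref{foldode}, $a_2(\tau)$ increases, the
other $a_j$ are constant, and $c(T)<0$ for large $T$. Thus $Q_{H(\tau)}>0$ on
$\partial\Gamma\setminus\{0\}$ for all $\tau\leq T$. The argument of
Section~\ref{oneridge}, applied to boundary points only, gives
$\max_{\partial\Omega_\eps}u_\eps=u_\eps(0)$. On the other hand,
Lemma~\ref{evolve}(i) with $r=\delta$ gives $u_\eps(0,\delta)>u_\eps(0)$.

By simplicity and Lemma~\ref{stable}, $u_\eps$ is odd under the reflection
exchanging the poles. So the corresponding inequality holds for the minimum. Each
of the three steps changes the radial function by an arbitrarily small amount in
Lipschitz norm. Finally, mollify the radial function. Lemma~\ref{stable} preserves
simplicity and both strict inequalities.\qed

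\subsection{Proof of Theorem~\ref{near}(ii)}

Suppose that $\|\varphi_m\|_{C^{1,\alpha}}\to0$, and that normalized first
eigenfunctions $u_m$ of $\Omega_m=\Omega(\varphi_m)$ have interior maximum points
$x_m$. By Schauder estimates, a subsequence converges in $C^1$ to a first
eigenfunction $u=F(|x|)\,x\cdot p/|x|$ of $B$, with $|p|=1$, and $x_m\to p$. Here
$F''(1)<0$; see Section~\ref{proofstart}.

Let $d_m=\dist(x_m,\partial\Omega_m)$, let $n_m$ be the normal at a boundary point
nearest to $x_m$, and put $h_m=n_m\cdot\nabla u_m$. The function $u_m(x_m)-u_m$ is
nonnegative, vanishes at $x_m$, and has bounded Laplacian and zero normal
derivative. Harnack's inequality up to the boundary bounds it by $C|x-x_m|^2$, so
$|\nabla u_m(x)|\leq C|x-x_m|$. On the boundary $h_m=(n_m-n)\cdot\nabla u_m$, and
therefore $|h_m(x)|\leq C|x-x_m|^{1+\alpha}$ there.

With the Poisson kernel $P_m$ and the Dirichlet Green function $G_m$ of
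$\Omega_m$,
\[
0=\frac{h_m(x_m)}{d_m}=\int_{\partial\Omega_m}\frac{P_m(x_m,\cdot)}{d_m}h_m
+\lambda_1(\Omega_m)\int_{\Omega_m}\frac{G_m(x_m,\cdot)}{d_m}h_m.
\]
In uniformly $C^{1,\alpha}$ domains, $P_m(x_m,x)\leq Cd_m|x-x_m|^{-d}$ and
$G_m(x_m,x)\leq Cd_m|x-x_m|^{1-d}$ \cite{Widman}. The points within distance $r$
of $x_m$ thus contribute $O(r^\alpha)$. Away from $p$, boundary $C^{1,\alpha}$
estimates show that the two kernels divided by $d_m$ converge to the inward normal
derivatives at $p$ of the kernels of $B$. By the same representation on $B$, the
right side tends to the inward derivative of $p\cdot\nabla u$ at $p$. That
derivative is $-F''(1)\ne0$, a contradiction. For minima, replace $u_m$ by
$-u_m$.\qed

\subsection{Proof of Theorem~\ref{convex}}

Let $k=d-3\geq10$, and fix $t_2<\eta_0$ and $t_1$ as in Lemma~\ref{profile}. Start
with the domain of Lemma~\ref{start}(ii), and add ridges in directions
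$1,\ldots,10$ in this order. We get a convex admissible $\Omega'$ with positive
Hessian, in which $c$ is as close as we wish to $2^{-10}$, and $a_i$ to $2^{-i}$
for $i\leq10$. Choose $\theta$ from Lemma~\ref{profile} so small that, by
Lemma~\ref{thin}, $K_\theta$ is admissible and Lemma~\ref{sign} applies to its
Hessian. With $T$ from that lemma, define $\Omega_\eps$ by \eqref{last}.

Suppose that, along a sequence $\eps\to0$, the maximum of $u_\eps$ is attained at
a boundary point. These points tend to $0$, so they have the form
$\Phi_\eps(x_\eps)$, where $x_\eps\in\partial\Gamma$ minimizes $v_\eps$.

We first locate their scale. For each $\tau\in(\tau_*,T)$ we have $c(\tau)<0$, so
Lemma~\ref{evolve}(i) gives $\min v_\eps\leq-c_0e^{-2\tau/\eps}$, with $c_0$
depending on $\tau$. It also gives $v_\eps(x_\eps)=O(|x_\eps|^2)$. Hence
$r=|x_\eps|>0$ and, along a subsequence,
\[
\eps\log(1/r)\to\tau\leq\tau_*,\qquad x_\eps/r\to\xi\in\partial\Gamma,\qquad
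Q_{H(\tau)}(\xi)\leq0.
\]
By Lemma~\ref{sign}, this forces $\tau=\tau_*$ and $\xi=(0,y)$ with
$y\in\partial\Sigma_\theta$.

Since $c(\tau_*)=0$ and $X$ has no $w$ component, Lemma~\ref{evolve}(ii) applies.
Compare $x_\eps=(w_\eps,y_\eps)$ with $(w_\eps,|y_\eps|y_*)$. The form
$Q_{H_\eps}$ takes the same value at both points, and $v_\eps$ is minimal at the
first. In the limit we get $e(0,y)\leq e(0,y_*)$, contrary to
Lemma~\ref{profile}.

Thus $\max_{\overline\Omega_\eps}u_\eps>\max_{\partial\Omega_\eps}u_\eps$ for
small $\eps$. By Lemma~\ref{stable}, this inequality and simplicity persist for
smooth convex domains close to $\Omega_\eps$.\qed

\subsection{Proof of Theorem~\ref{ratio}}

For $x\in\overline B$ and $\omega\in\Sph$, the kernel $G_\beta(x,\omega)$ is
smooth when $x\ne\omega$, and near the diagonal it is positive and comparable to
$|x-\omega|^{2-d}$. If $\nu$ is replaced by the uniform probability measure on
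$\Sph$, then $W_\nu$ is radial with normal derivative $-1/|\Sph|$. It therefore
equals $bj_\beta$ with $b>0$, since $j_\beta>0>j_\beta'$ on $(0,1]$.

As $N\to\infty$, we can choose the $p_j$ so that $\nu$ tends weakly to the uniform
measure. Independent uniform choices do this almost surely. The continuous kernels
$\min(G_\beta,L)$ bound $G_\beta$ from below. Letting $N\to\infty$ and then
$L\to\infty$ gives
\begin{equation}\label{upper}
W_\nu\leq bj_\beta+o(1)\ \text{ uniformly on }\overline B,\qquad
W_\nu\to bj_\beta\ \text{ in }C^2_{\rm loc}(B).
\end{equation}

Fix a large $N$. Since $E$ has dimension $d-2$, Fatou's lemma gives
$W_\nu(x)\to-\infty$ as $x\to E$. Choose a small $s$ such that $W_\nu<-1$ on
$\{x\in\overline B:\dist(x,E)=s\}$. For small $\eps$, the eigenfunction $u$ of
Lemma~\ref{finlemma} is negative on this set and positive at $0$. By Courant's
theorem, $\{u>0\}$ is connected. It is therefore contained in
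$\{x\in\overline B:\dist(x,E)\geq s\}$, where $u\to W_\nu$ uniformly. By
\eqref{upper}, up to errors as small as we wish,
\[
u(0)=b,\qquad \max_{\partial\Omega^{\rm fin}_\eps}u\leq bj_\beta(1).
\]
Choosing $\beta$ close to $\mu_B$ gives the asserted ratio.

We locate the maximum as in \cite{AB}. Central symmetry and simplicity give
$\nabla u(0)=0$. By \eqref{upper} and interior estimates, $u$ is strictly concave
on a fixed ball about $0$, and is less than $u(0)$ outside that ball.\qed

\section{Proofs of the auxiliary results}\label{proofs}

We use the De Giorgi--Nash--Moser estimates up to a Lipschitz boundary with Neumann
conditions \cite{Nittka}. On convex domains, stated with averaged $L^2$ norms on
balls, their constants depend only on the dimension. The reason is that Moser's
method needs only volume doubling and the Poincar\'e inequality on balls
\cite{SC}, and both hold uniformly on convex sets.

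\subsection{Proof of Lemma~\ref{stable}}

The radial maps $\Omega\to\Omega_m$ are uniformly bi-Lipschitz, and their
derivatives tend to $I$ in measure. The pulled-back forms are therefore uniformly
elliptic, with coefficients converging in measure. Dominated convergence gives the
upper min--max bounds. Compactness and weak lower semicontinuity give the lower
bounds and the $L^2$ convergence of simple eigenfunctions. The uniform H\"older
estimate makes that convergence uniform.\qed

\subsection{Proof of Lemma~\ref{evolve}}

We omit $\eps$ from $v_\eps$ and $v_{\eps,r}$. For test functions supported in a
fixed ball $B_{r_0}$, not necessarily vanishing on $\partial\Gamma$,
\begin{equation}\label{weak}
\int_\Gamma(A\nabla v\cdot\nabla\psi+F\psi)=0.
\end{equation}
Here $A=\det(D\Phi_\eps)D\Phi_\eps^{-1}D\Phi_\eps^{-\mathsf T}$ and
$F=\lambda_1(\Omega_\eps)\det(D\Phi_\eps)\,u_\eps\circ\Phi_\eps$. Put
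$F_0=\lambda_1(\Omega_\eps)u_\eps(0)$. By \eqref{A} and the H\"older estimate,
there is $\alpha\in(0,1)$ such that, on $\Gamma\cap B_r$,
\[
|A-I|+|F-F_0|\leq C\eta(r),\qquad
\eta(r)=\eps\mathbf1_{\{r>\delta/C\}}+r^\alpha.
\]
The sum of $\eta$ over the dyadic radii below $r_0$ is bounded independently of
$\eps$.

\paragraph{1. Approximation by quadratic forms.}
Let $Q^r$ minimize $\|\nabla(v_r-Q)\|_{L^2(\Gamma\cap B)}$ among the forms $Q=Q_H$
with $\Delta Q=F_0$, and let $E(r)$ be the minimum. Let $h$ be the harmonic
function on $\Gamma\cap B$ that has zero normal derivative on $\partial\Gamma$ and
equals $v_r-Q^r$ on $\Gamma\cap\Sph$. Then $\|\nabla h\|_2\leq E(r)$ and, by
\eqref{weak},
\[
\|\nabla(v_r-Q^r-h)\|_2\leq C\eta(r)\big(1+|Q^r|+E(r)\big).
\]
Expand $h$ in homogeneous functions, which are orthogonal in energy. By (G), its
quadratic term can be added to $Q^r$, and its other nonconstant terms have degree
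at least $4$. Hence
\begin{equation}\label{iterate}
E(r/2)\leq\tfrac14E(r)+C\eta(r)\big(1+|Q^r|+E(r)\big).
\end{equation}
For $r/2\leq r'\leq r$, the form $Q^r$ is a competitor at scale $r'$. So
$E(r')+|Q^{r'}-Q^r|\leq C_1E(r)$.

It follows that $1+|Q^r|+2C_1E(r)$ grows by a factor of at most $1+C\eta(r)$ when
$r$ is halved. It is therefore bounded uniformly in $r$ and $\eps$. Write
$\tau(r)=\min\{T,\eps\log(1/r)\}$. Iterating and summing \eqref{iterate} now
gives, for $r'<r$,
\begin{equation}\label{slow}
E(r)\leq C(\eps+r^\alpha),\qquad
|Q^{r'}-Q^r|\leq C\big(\eps+r^\alpha+\tau(r')-\tau(r)\big).
\end{equation}
The function $v_r-Q^r$ vanishes at $0$ and solves a uniformly elliptic equation
with bounded data of size $O(\eta(r))$. Thus, after decreasing $\alpha$ if
necessary,
\begin{equation}\label{holder}
\|v_r-Q^r\|_{C^\alpha(\Gamma\cap B_{1/2})}\leq C(\eps+r^\alpha).
\end{equation}

By \eqref{slow} and the Arzel\`a--Ascoli argument, each sequence $\eps\to0$ has a
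subsequence along which (i) holds for some Lipschitz curve $H(\tau)$. The
convergence also holds in $H^1_{\rm loc}(\overline\Gamma)$. Letting $\eps\to0$ and
then $r\to0$ in \eqref{slow} and \eqref{holder}, and using Lemma~\ref{stable},
gives $H(0)=H_0$. To prove (i), it remains to show that the curve solves
\eqref{ode}.

\paragraph{2. The first variation.}
At scales with $0<\tau<T$, condition \eqref{B} shows that $(A-I)/\eps$ and
$(F-F_0)/\eps$ converge boundedly and almost everywhere after rescaling. With
$Q=Q_{H(\tau)}$, their limiting contribution to the integrand of \eqref{weak} is
\[
\mathcal B(Q,\psi)=\big((\dv X)I-DX-DX^{\mathsf T}\big)\nabla Q\cdot\nabla\psi
+(\dv X)\psi\Delta Q.
\]
Differentiation gives $\mathcal B(Q,\psi)=\dv W+(X\cdot\nabla Q)\Delta\psi$, where
\[
W=X(\nabla Q\cdot\nabla\psi+\psi\Delta Q)-(X\cdot\nabla Q)\nabla\psi
-(X\cdot\nabla\psi)\nabla Q.
\]
Suppose that $\psi=Z_i$, or that $X\cdot\nabla Q=0$. Then $\mathcal B=\dv W$, and
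$W\cdot n=-g(\nabla Q\cdot\nabla\psi+\psi\Delta Q)$ on $\partial\Gamma$. We
integrate by parts on each face. There are no edge terms, because $\nabla Q$ is
tangent to the edges. Since $D^2Q(n,n)=c$ and $x\cdot\nabla g=g$,
\[
\dv_{\partial\Gamma}(g\nabla Q)-g\Delta Q=\nabla Q\cdot\nabla g-cg=J_H.
\]
For $\psi=Z_i$ we work between two spheres, whose contributions cancel by
homogeneity. We obtain
\begin{equation}\label{variation}
\int_{\Gamma\cap\Sph}\mathcal B(Q,Z_i)=\int_{\partial\Gamma\cap\Sph}J_HZ_i,
\qquad
\int_\Gamma\mathcal B(Q,\psi)=\int_{\partial\Gamma}J_H\psi,
\end{equation}
the second identity holding for $\psi\in C_c^\infty(\R^d)$ when
$X\cdot\nabla Q=0$.

\paragraph{3. The differential equation.}
Let $0<\tau_1<\tau_2<T$ and $r_m=e^{-\tau_m/\eps}$. Take a smooth compactly
supported radial function $\chi$ equal to $1$ near $0$, and test \eqref{weak} with
$\psi=(\chi(x/r_1)-\chi(x/r_2))Z_i$.

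The function $Z_i$ is harmonic, has zero normal derivative, and is homogeneous of
degree $-d$. The second and fourth moments of the sphere give
\[
\int_{\Gamma\cap\Sph}Z_i=0,\qquad
(d+2)\int_{\Gamma\cap\Sph}Q_HZ_i=\kappa\big(a_i-\Delta Q_H/d\big).
\]
Hence $\int(\nabla v\cdot\nabla\psi+F_0\psi)=-\int v\Delta\psi$. This integral is
carried by two annuli, at the scales $r_1$ and $r_2$. By Step 1 and Green's
formula, it tends to $\kappa(a_i(\tau_2)-a_i(\tau_1))$.

In the rest of \eqref{weak}, each dyadic annulus contributes $O(\eps)$. By
dominated convergence and \eqref{variation}, the total tends to
$\int_{\tau_1}^{\tau_2}\int_{\partial\Gamma\cap\Sph}J_{H(\tau)}Z_i\,d\tau$. This
is the first equation in \eqref{ode}. The second holds because $\Delta Q^r=F_0$
for all $r$.

\paragraph{4. The next term.}
For (ii), take $Q_{H_\eps}=Q^r$. Now $r^\alpha=o(\eps)$. Apply \eqref{slow} and
\eqref{holder} at scale $2Lr$, for a fixed $L\geq1$. They show that
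$(v_r-Q^r)/\eps$ is bounded in $H^1\cap C^\alpha(\Gamma\cap B_L)$, with supremum
norm at most $CL^2(1+\log L)$ for small $\eps$. A subsequential limit $e$ thus has
the stated growth. Dividing \eqref{weak} by $\eps$ gives
$\int\nabla e\cdot\nabla\psi=-\int\mathcal B(Q,\psi)$, and \eqref{variation}
yields \eqref{corrector}.\qed

\subsection{Proof of Lemma~\ref{start}}\label{proofstart}

(i) The first eigenspace of $B$ is spanned by the functions $F(r)\omega_i$, where
$F(r)=r^{1-d/2}J_{d/2}(\sqrt{\mu_B}\,r)$ increases on $[0,1]$ and $F'(1)=0$. The
function $F(r)\omega_d$ has its unique maximum at a pole. There, up to
normalization, $a=F(1)$ and $c=-F''(1)$. The product formula for the Bessel
function gives
\[
1-\frac{rF'(r)}{F(r)}=2\sum_m\frac{r^2}{r_m^2-r^2},
\]
where the $r_m>1$ are the positive zeros of $F$. The right side is a power series
in $r^2$ with positive coefficients and no constant term. Its value at $1$ is $1$,
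so its derivative $c/a$ there is at least $2$.

Stretch the last coordinate by the factor $1+s$. The $d$ eigenfunctions lie in
different parity classes. For each of them, normalized in $L^2$, the eigenvalue
has derivative $-2\int(\partial_du)^2$ at $s=0$. Put $P=F'-F/r$ and $L=F/r$. The
spherical mean of $(\partial_d(F\omega_d))^2-(\partial_d(F\omega_1))^2$ is
\[
\frac{2P^2}{d(d+2)}+\frac{2PL}d+L^2,
\]
which is positive because $d>2$. So $\lambda_1$ is simple for small $s>0$, and its
eigenfunction is $C^2$ close to $F\omega_d$. Its gradient vanishes at the pole, by
symmetry and the boundary condition. It is strictly concave near the pole, which
is therefore its unique maximum point.

(ii) For $s=0$, the eigenvalue $\lambda_1=1$ is simple, with eigenfunction
$\cos z$. Analytic perturbation theory and the $L^\infty$ estimate give, with a
suitable normalization,
\[
u_s((1+sz)w,z)=\cos z+s\sum_iU(w_i,z)+o(s)
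\]
uniformly. Here $U$ is even in $w$ and solves $(\Delta+1)U=0$ on
$(-1,1)\times(0,\pi)$, with $U_w(1,z)=-\sin z$ and with $U_z=0$ for $z=0,\pi$. The
eigenvalue has no first-order term, since $\int_0^\pi\sin z\cos z\,dz=0$. By
reflection and interior estimates, $(u_s-\cos z)/s\to\sum_iU(w_i,z)$ in $C^2$ near
$0$.

On $0<w<1$, the function $U_w$ solves the same equation, with values $0$ and
$-\sin z$ on the two sides. The maximum principle applies because $1<\pi^2$. Thus
$U_w(w,0)<0$ for $0<w<1$, and $U_{ww}(0,0)<0$ by Hopf's lemma. The expansion now
shows that maximum points of $u_s$ tend to $0$. On a fixed neighborhood of $0$ we
have $\partial_z^2u_s\leq-1/2$ and $D_w^2u_s\leq-c_0sI$, and the mixed derivatives
are $O(s)$. So $u_s$ is strictly concave there. Since $\nabla u_s(0)=0$, the
assertions follow.\qed

\subsection{Proof of Lemma~\ref{thin}}

Test functions independent of $y'$ give
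$\limsup\lambda_j(K_\theta)\leq\lambda_j(\Omega')$. By convexity, the
corresponding eigenfunctions of mean square one are bounded and equicontinuous.
Along subsequences they converge uniformly to orthonormal functions on $\Omega'$.
Averaging in $y'$ over the part $z>\theta$ does not increase energy, so lower
semicontinuity gives the reverse inequality. Hence $\lambda_1(K_\theta)$ is
simple, and its eigenfunction $u_\theta$ converges uniformly to that of $\Omega'$.
In particular, $u_\theta$ is invariant and its maximum points tend to $0$.

In a fixed ball about $0$, the domain is $\R^k\times P_\theta$, where
$P_\theta=\{z>0,\ y'\in\theta\min(z,\theta)D\}$. The $w$-derivatives of $u_\theta$
solve the same Neumann equation there. By difference quotients and the uniform
estimates, they too are bounded and equicontinuous, and so they converge
uniformly. Thus $D_w^2u_\theta<0$ on a fixed ball $B_{r_0}$, and by evenness all
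maximum points have $w=0$.

The function $g_\theta(y)=u_\theta(0)-u_\theta(0,y)$ has zero normal derivative on
$\partial P_\theta\cap B_{r_0}$. Its Laplacian is
$\lambda_1u_\theta+\Delta_wu_\theta$, which is bounded and tends to $c$ as
$\theta\to0$ and $y\to0$. We need the following observation. Let $r_\theta\to0$
and $L_\theta\to L\in[1,\infty]$, and suppose that the functions
$G_\theta=g_\theta(r_\theta\,\cdot)/(L_\theta r_\theta^2)$ are bounded on $B_4$.
Then a subsequence converges uniformly on $B_2$ to a function $G(z)$ with
\begin{equation}\label{flux}
G(0)=0,\qquad \frac{cz}{3L}\leq G'(z)\leq\frac{cz}L.
\end{equation}
Indeed, compactness comes from the H\"older estimate. By the divergence theorem,
the mean of $\partial_zG_\theta$ over the section at height $z$ is $c/L+o(1)$
times the ratio of the volume below the section to its area. This ratio lies in
$[z/3,z]$. The walls have slope $O(\theta)$, so this mean differs from the
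derivative of the mean of $G_\theta$ by $O(\theta)$ in $L^2_{\rm loc}(0,2)$, by
Caccioppoli's inequality. This proves \eqref{flux}.

Suppose that $(0,y_\theta)$ are maximum points with $y_\theta\ne0$, along a
sequence $\theta\to0$. Let $L_\theta$ be the maximum of
$r^{-2}\sup_{B_r}|g_\theta|$ over $|y_\theta|\leq r\leq r_0$, attained at
$r_\theta$. If $L_\theta\to\infty$ along a subsequence, then $r_\theta\to0$, and
\eqref{flux} gives $G=0$, although $\sup_{B_1}|G_\theta|=1$. So $L_\theta$ is
bounded. We may then use \eqref{flux} with the radii $|y_\theta|$ and with $L=1$.
It gives $G(1)>0$, although $g_\theta(y_\theta)\leq0$.

Thus $K_\theta$ is admissible. Its entries $a_i$ converge, and so does
$\sum a_i+3c=\lambda_1(K_\theta)$. This identifies the limit of its Hessian.\qed

\subsection{Proof of Lemma~\ref{sign}}

The inactive entries are constant. By Section~\ref{cutode} and continuous
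dependence, it suffices to treat \eqref{pump} with $M=M(f)$ and the exact data
$a_i=2^{-i}$, $c=2^{-10}/3$. We show that on $[0,1]$ this solution has $c'<0$ and
$2^{-10}\leq a_i\leq1/2$, and that $c(1)<0$.

\paragraph{The matrix.}
Let $s=|\tilde w|$, and use the measure $s^4\,ds\,dt$ on $s,t>0$. In the region
$\mathrm I=\{s<\frac34+\frac t3\}$ we have $tf_t=t/3$ and $f_s=0$. In its
complement $\mathrm{II}$ we have $f_t=0$ and $sf_s=s$. With sums over
$6,\ldots,10$, put
\[
p=M_{11}=\int_{\mathrm I}\frac t3G_{tt},\qquad
q=-\sum_iM_{i1}=-\int_{\mathrm I}\frac t3\Delta_{\tilde w}G,\qquad
\gamma=\sum_{i,j}M_{ij}=\int_{\mathrm{II}}s\Delta_{\tilde w}G.
\]
Integration by parts moves these integrals to the line $s=\frac34+\frac t3$, with
one more term in $p$ from $t=0$. On that line write
$L=1+t^2+s^2=\frac{25}{16}+\frac t2+\frac{10}9t^2$. Then
\begin{align*}
p&=\frac1{15}\Big(\frac35\Big)^5
+\frac19\int_0^\infty s^4\big(L^{-7/2}+7t^2L^{-9/2}\big)dt,\qquad
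q=\frac73\int_0^\infty ts^5L^{-9/2}dt,\\
\gamma&=\int_0^\infty\Big(7s^6L^{-9/2}+s^4L^{-7/2}+\frac45s^2L^{-5/2}
+\frac8{15}L^{-3/2}\Big)dt.
\end{align*}
Integrating in $t$ shows also that $\sum_jM_{1j}=\int_{\mathrm{II}}sG_{tt}=-q$.
These integrals are elementary. After the powers of $s$ are expanded, every term
is a multiple of a derivative, of order at most three in $(x,y,z)$, of
\[
\int_0^\infty(x+2yt+zt^2)^{-3/2}dt=\frac1{\sqrt x\,(\sqrt{xz}+y)}
\]
at $(25/16,\,1/4,\,10/9)$. Evaluating them gives
\begin{equation}\label{numbers}
0.02225<p<0.02235,\qquad0.03415<q<0.03425,\qquad0.656<\gamma<0.657.
\end{equation}
The inequality $q>p$ is what lets a large $a_1$ push $c$ down.

\paragraph{The solution.}
Let $\bar a$ be the mean of $a_6,\ldots,a_{10}$, and put $b=a_1-c$ and
$h=\bar a-c$. By the symmetry among these five indices, \eqref{pump} gives
\[
a_1'=-pb+qh,\qquad5\bar a'=qb-\gamma h,\qquad3c'=-(q-p)b+(\gamma-q)h.
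\]
Multiply the solution by $3\cdot2^{10}$. Initially $c=1$,
$(a_6,\ldots,a_{10})=(48,24,12,6,3)$, $b=1535$ and $h=17.6$. In the rectangle
$1501\leq b\leq1535$, $17.6\leq h\leq28.4$, the bounds \eqref{numbers} give
$-34<b'<0$ and $0<h'<10.8$. The solution therefore stays in this rectangle for
$0\leq\tau\leq1$, and
\[
3c'\leq-0.0118\,(1535-34\tau)+0.623\,(17.6+10.8\tau)<-7(1-\tau).
\]
Thus $c'<0$ and $c(1)<1-7/6<0$. Also, $a_1$ decreases and stays above $1500$,
while $\bar a$ increases and stays below $30$.

Finally, for $6\leq j\leq10$ we have
$(a_j-\bar a)'=-(M_{66}-M_{76})(a_j-\bar a)$. The number $M_{66}-M_{76}$ is a
positive multiple of
\[
\int_{\R^6}\frac{f_s}s\,w_6^2(w_6^2-w_7^2)(1+|w|^2)^{-11/2}dw.
\]
This is positive, as one sees by symmetrizing in $w_6,w_7$. So the deviations from
$\bar a$ shrink, and these five entries stay in $[3,60]$.\qed

\subsection{Proof of Lemma~\ref{profile}}

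\paragraph{1. Separation of variables.}
Central projection identifies $\Sigma_\theta$ with $\theta D$, with metric
distortion $1+O(\theta^2)$. Hence, as $\theta\to0$, we have
$\theta^2\mu_j/\Lambda_j\to1$ uniformly in $j$, and $\phi_1\to\psi_D$ uniformly
after a choice of sign. Also $\|\phi_j\|_\infty\leq C\Lambda_j$ and
$\Lambda_j\geq c_0j$. Let $\partial_i\Sigma_\theta$ be the union of the sides of
class $i$, and put
\[
b_{ij}=\frac{\sigma_i}{|\Sigma_\theta|}\int_{\partial_i\Sigma_\theta}\phi_j.
\]
For small $\theta$ we have $|b_{ij}|\leq C\Lambda_j$ and, by \eqref{polygon},
$b_{11}\geq c_0$.

For $\mu\geq20$, let $U_i^\mu(w,\rho)$ be the solution on $\R^6\times\R^3$,
homogeneous of degree $2$, of
\begin{equation}\label{U}
(-\Delta+\mu\rho^{-2})U=\rho^{-1}\sum_ma_mw_m\partial_mf_i.
\end{equation}
On the unit sphere the operator is $-\Delta_{S^8}-18+\mu\rho^{-2}$. Its
zeroth-order coefficient is at least $2\rho^{-2}$, and
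$0\leq w_m\partial_mf_i\leq C$ there. So $U_i^\mu$ exists and is unique, it
increases with each $a_m$, and $0\leq U_i^\mu\leq C|x|^2$.

Let $e_j(w,\rho)$ be the coefficient of $\phi_j$ in $e$, where $j\geq1$. By
\eqref{corrector}, the function $(e_j+\sum_ib_{ij}U_i^{\mu_j})\phi_j$ is Neumann
harmonic on $\Gamma$. It grows at most cubically and has mean zero over
$\Sigma_\theta$, so it vanishes by (G). Therefore
\begin{equation}\label{series}
e(0,y)=\text{const}-\sum_{j\geq1}\sum_{i=1,2}b_{ij}U_i^{\mu_j}(0,1)\phi_j(y)
\qquad(y\in\overline\Sigma_\theta).
\end{equation}
The next step shows that this series converges uniformly.

\paragraph{2. The size of the coefficients.}
Let $m_i(\mu)$ be the value of $U_i^\mu(0,1)$ when all $a_m=1$. In general that
value lies between $2^{-11}m_i(\mu)$ and $m_i(\mu)$. We claim that, for large
$\mu$ and with absolute constants,
\begin{equation}\label{decay}
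m_i(\mu)\leq Ce^{-c_0t_i\sqrt\mu},\qquad
m_1(\mu)\geq c_0t_1\mu^{-1}e^{-Ct_1\sqrt\mu}.
\end{equation}
The right side of \eqref{U} vanishes on the ball of radius $t_i/2$ about
$(0,y_*)$, where the potential is at least $\mu/4$. Comparison with a sum of
hyperbolic cosines gives the upper bound. The right side for $i=1$ is at least
$c_0t_1$ on the ball of radius $t_1$ about the point with $t=3t_1$, $\tilde w=0$,
$y=y_*$. So $U_1^\mu\geq c_0t_1/\mu$ on the concentric ball of half the radius.
The weak Harnack inequality, along a chain of $O(t_1\sqrt\mu)$ balls of radius
$\mu^{-1/2}$, gives the lower bound.

Fix $t_1$ so small compared with $t_2$ that \eqref{decay} implies
$m_2(\mu)/m_1(\mu)\to0$ as $\mu\to\infty$.

\paragraph{3. The choice of $\theta$.}
Let $\eta>0$. Since $\Lambda_2>\Lambda_1$, there is an integer $N$ such that
$\sum_{j\geq2}\Lambda_j^2(\mu_1/\mu_j)^N<\eta$ for all small $\theta$. By
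\eqref{decay}, the positive continuous function $\mu^Nm_1(\mu)$ tends to $0$. It
therefore attains its maximum on every half-line $[\mu_0,\infty)$. Since $\mu_1$
depends continuously on $\theta$ and tends to infinity, there are arbitrarily
small $\theta$ for which $\mu_1$ is such a maximum point. For these,
\[
m_1(\mu_j)\leq(\mu_1/\mu_j)^Nm_1(\mu_1),\qquad m_2(\mu_j)\leq\eta\,m_1(\mu_j)
\qquad(j\geq1).
\]
The term $i=j=1$ then dominates \eqref{series}. For $y\in\partial\Sigma_\theta$,
\[
e(0,y)-e(0,y_*)\geq
m_1(\mu_1)\Big[2^{-11}b_{11}\big(\phi_1(y_*)-\phi_1(y)\big)-C\eta\Big].
\]
By \eqref{polygon}, this is positive when $\eta$ and $\theta$ are small.\qed

\subsection{Proof of Lemma~\ref{finlemma}}

Write $U=U_\eps$, $\Omega=\Omega_\eps^{\rm fin}$, and
$A=\Omega\setminus\overline B$. Let $F(r)>0$ be the mixed eigenfunction of the
annulus, with $\int_1^RF^2r^{d-1}dr=1$, extended by zero to $B$. Then
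$\int_\Omega F^2=|U|\to0$.

The Poincar\'e constant of $U$ is bounded as $\eps\to0$. Indeed, each band
$\{|p_j\cdot\omega|<\eps\}$ is uniformly bi-Lipschitz to
$S^{d-2}\times(-\eps,\eps)$, and $S^{d-2}$ is connected. The bands cross
transversally. By the trace inequality on $S^{d-2}$, the mean of a function over
the intersection of two bands differs from its mean over either band by at most
$C$ times the root mean square of its gradient.

Let $v$ have mean zero on $\Omega$ and satisfy $\|v\|_{H^1}^2=O(|U|)$. Then
$(\int_Bv)^2=(\int_Av)^2=O(|U|^2)$, so
\[
\int_B|\nabla v|^2\geq\mu_B\int_Bv^2-o(|U|).
\]
The Sobolev trace inequality on $B$ gives
$\int_Uv^2\leq C|U|^{1/(d-1)}\|v\|_{H^1(B)}^2=o(|U|)$. On $A$, split $v$ into its
mean over $U$ and a remainder. After subtracting the values at $r=1$, apply the
spectral gap of the mixed radial problem to the mean. To the remainder, apply the
lower bound $\beta$ on each ray, together with the Poincar\'e inequality on $U$.
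Since $\mu_B>\beta$, we get, for a number $t$ depending linearly on $v$,
\[
\int_\Omega|\nabla v|^2\geq\beta\int_\Omega v^2+c_0\int_\Omega(v-tF)^2-o(|U|).
\]

Testing with $F$ minus its mean gives $\lambda_1\leq\beta+o(1)$. Hence
$\lambda=\lambda_1\to\beta$ and $\liminf\lambda_2\geq\beta+c_0$. A first
eigenfunction with $\int u^2=|U|$ and a suitable sign satisfies
$\int(u+F)^2=o(|U|)$. Consequently
\[
\int_\Omega|\nabla(u+F)|^2=\lambda\int u^2+2\lambda\int uF+\beta\int F^2=o(|U|).
\]

Let $x$ range over a compact subset of $\overline B\setminus E$. Put
$\psi=G_\lambda(x,\cdot)$ on $B$, and $\psi(r\omega)=G_\lambda(x,\omega)$ on $A$.
This is a valid test function, since $u$ is smooth near $x$. It is uniformly
bounded in $C^1(A)$, and $\nabla F\cdot\nabla\psi=0$. Therefore, uniformly in $x$,
\[
u(x)=\int_B(\nabla u\cdot\nabla\psi-\lambda u\psi)
=-\int_A(\nabla u\cdot\nabla\psi-\lambda u\psi)
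=-\beta\int_AF\psi+o(|U|).
\]
Normalized surface measure on $U$ converges weakly to $\nu$. Dividing $u$ by the
positive number $\beta|U|\int_1^RFr^{d-1}dr$ gives the limit $W_\nu$.\qed

\end{document}
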